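\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{openq}[theorem]{Open Question}
\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\MF}{\textsf{Max-Flow}}
\newcommand{\EGS}{\textsc{Expanders-Guided Storing}}
\newcommand{\BAL}{\textsc{Balancing}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\mov}{mov}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\dev}{dev}
\newcommand{\complication}[2]{\begin{center}\fbox{\begin{minipage}{.95\linewidth}\textbf{#1}\par\smallskip #2\end{minipage}}\end{center}}

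\title{Semi-Streaming Algorithms for Max-Flow in $\tO(\sqrt n)$ Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A maximum flow in an $n$-node graph may use $\Omega(n^2)$ arcs, while a semi-streaming algorithm has only $\tO(n)$ bits of memory.

We give a deterministic semi-streaming algorithm that solves \MF{} exactly in $\tO(\sqrt n)$ passes, in directed graphs with polynomially bounded capacities and no parallel arcs. It also solves minimum-cost flow. Previously, this number of passes required $\tO(n^{1.5})$ space and randomization. As a consequence, the number of passes for exact bipartite matching drops from $n^{3/4+o(1)}$ to $\tO(\sqrt n)$, matching the best bound known even for directed reachability. More generally, $\tO(p)$ passes and $\tO(n^2/p^2)$ space suffice for every $1\le p\le\sqrt n$.

Abboud, Krauthgamer and Trabelsi used the expanders of a simple graph to decide which cuts to compute for a Gomory--Hu tree. We use their idea to decide which arcs to remember.
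\end{abstract}

\section{Introduction}

The theory of network flows starts from a duality between an object that may be very large and one that is always small.

\begin{theorem}[Ford and Fulkerson \cite{FF56}]
In every directed graph with arc capacities, the maximum value of an $(s,t)$-flow equals the minimum capacity of an $(s,t)$-cut.
\end{theorem}

A cut takes one bit per node, so it fits in the memory of a \emph{semi-streaming} algorithm \cite{FKM05}. Such an algorithm reads the arcs in sequential passes and keeps $\tO(n)$ bits, where $n$ is the number of nodes.\footnote{The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$.} The difficulty is to find the cut in few passes. Even deciding whether its capacity is zero, which is directed reachability, takes $n^{1/2+o(1)}$ passes with the best algorithm known \cite{JLS19,AJJST22}. For \MF{}, a comparable number of passes was reached only recently, and with $\tO(n^{1.5})$ space \cite{BSW26}.

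\begin{openq}\label{oq1}
Can \MF{} be solved exactly in $\tO(n)$ space with no more passes than are known for reachability?
\end{openq}

The best-studied special case is bipartite matching, where the whole solution fits in memory. Here the record is $n^{3/4+o(1)}$ passes \cite{AJJST22}.

\begin{openq}\label{oq2}
Can a maximum bipartite matching be found in $\tO(n)$ space and $O(n^{3/4-\eps})$ passes, for some fixed $\eps>0$?
\end{openq}

\subsection{Results}

We answer both questions positively. Throughout, capacities, costs and weights are integers of absolute value $n^{O(1)}$, and the input has no parallel arcs (opposite arcs are allowed). A flow may be too large to store, so it is written to a write-only output during the last pass.

\begin{theorem}\label{thm:flow}
There is a deterministic algorithm that finds a minimum $(s,t)$-cut and an integral maximum $(s,t)$-flow of a directed graph, using $\tO(\sqrt n)$ passes and $\tO(n)$ space.
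\end{theorem}

\paragraph{Matching and Shortest Paths}
The algorithm handles costs as well, so it applies to the standard special cases of minimum-cost flow.

\begin{corollary}\label{cor:match}
There are deterministic algorithms using $\tO(\sqrt n)$ passes and $\tO(n)$ space for maximum-weight bipartite matching, and for single-source reachability and exact distances in directed graphs with no negative cycle.
\end{corollary}

\paragraph{More Bounds}
Extra memory buys fewer passes, at a square-root rate. For example, the $\tO(n^{1.5})$ space used in \cite{BSW26} suffices for $\tO(n^{1/4})$ passes. The two statements above follow from the case $p=\sqrt n$ of our main theorem.

\begin{theorem}\label{thm:main}
For every $1\le p\le\sqrt n$ there is a deterministic algorithm that finds an integral minimum-cost circulation and optimal integral potentials, using $\tO(p)$ passes and $\tO(n^2/p^2)$ space.
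\end{theorem}

As usual in this model we bound passes and space, including the space of all internal computations. Running time is discussed in Section~\ref{sec:concl}.

\subsection{Previous Algorithms}

For bipartite matching, Liu, Song and Zhang \cite{LSZ20} implemented an interior point method on the dual program in $\tO(n)$ space and $\tO(\sqrt m)$ passes, where $m$ is the number of edges. On dense graphs this is $\tO(n)$ passes. Assadi, Jambulapati, Jin, Sidford and Tian \cite{AJJST22} obtained $n^{3/4+o(1)}$ passes for the unweighted problem. They find an approximate matching and then augment it using the randomized reachability algorithm of Jambulapati, Liu and Sidford \cite{JLS19}.

The closest earlier result is due to van den Brand, Song and Weng \cite{BSW26}. Their randomized algorithm for minimum-cost flow makes $\tO(\sqrt n)$ passes and uses $\tO(n^{1.5})$ space. It runs an interior point method with weights in the style of Lee and Sidford \cite{LS14}, and stores a compressed history of its steps. Our algorithm keeps no history: between steps it stores only one number per node.

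For undirected \emph{unweighted} graphs, two passes suffice for a minimum $(s,t)$-cut given $\tO(n^{5/3})$ space \cite{RSW18}, or even $\tO(n^{3/2})$ space \cite{KK26}. These methods do not appear to extend to capacities or directions.

\subsection{Technical Overview}\label{sec:overview}

This overview is informal. The main text describes the algorithm under simplifying assumptions, and the boxes explain how to remove them.

We work with node potentials $x$ and minimize a smoothed version of the dual objective, gradually lowering the smoothing parameter $\mu$. At any moment each arc $e$ has a \emph{scale} $\ell_e$ and a \emph{weight} $\nu_e\ge1$, and the total weight is $\tO(n^2)$. Say that an arc \emph{moves} if the potential difference across it changes by about $\ell_e$ or more. Arcs that do not move behave quadratically, and a spectral sparsifier represents all of them. Arcs that move must be known individually.

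If $\mu$ drops by a factor $1+1/p$, the arcs that move on the way to the new optimum have total weight $\tO(B)$, where $B=n^2/p^2$. So there is room to store them. The problem is that we learn which arcs move only after solving the problem that depends on them.

Here we use the key idea of Abboud, Krauthgamer and Trabelsi \cite{AKT21}. Faced with unknown cuts of bounded size, they decompose the graph into expanders and make two observations. First, in a simple graph, nodes of high degree can only form \emph{large} expanders, and there are few of those. Second, a cut of bounded size splits off only a few nodes of each expander. Thus one can deal with the bulk of an expander at once, and afford special treatment for the exceptions.

For us, the unknown cut is the set of moving arcs. Suppose that all arcs have the same scale and every node has weighted degree about $n$. We store the arcs between expanders. Inside an expander, all but $\kappa=\tO(B/n)$ nodes shift together. If a node keeps somewhat more than $\kappa$ representative arcs, then most of them lead to the bulk, whichever nodes turn out to be the exceptions. These $\tO(n\kappa)=\tO(B)$ arcs therefore feel every force that the forgotten arcs would exert.

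\complication{Complication 1: Weighted degree $n$ at every scale.}{A node may have few arcs at a given scale, and the scales change with $x$. Each node therefore has $O(\log n)$ thresholds. The threshold of level $D$ gives extra weight $D$ to roughly the $n/D$ incident arcs of smallest scale. The thresholds are variables of one jointly convex function, so the weights adapt without disturbing the analysis. Unlike leverage scores, these weights are computed to high precision from $\tO(n)$ bits.}

\complication{Complication 2: Too many arcs between expanders.}{A single expander decomposition leaves out far more than $B$ arcs. We use a spectral version of the two observations instead. The number of large expanders becomes the number of small eigenvalues, and the bulk of an expander becomes a smoothing operator. Only $\tO(B)$ arcs are left out (Claims~\ref{cl:few} and~\ref{cl:rigid}).}

The representatives yield a convex model that overestimates the objective on every relevant step.

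\complication{Complication 3: A constant-factor model is not enough.}{The cost of a moving arc grows linearly, so overestimating it by a constant factor may erase all progress. After minimizing the model, we fetch all arcs at the exceptional nodes and minimize again. Unless we have made the desired progress, each such round removes a $1/\mathrm{polylog}(n)$ fraction of the overestimate (Claim~\ref{cl:rounds}).}

\subsection{Related Work}

\paragraph{Lower bounds}
Reachability and matching require $n^{1+\Omega(1/p)}/p^{O(1)}$ space in $p$ passes \cite{GO16}, and $n^{2-o(1)}$ space in $o(\sqrt{\log n})$ passes \cite{CKP21}. With superpolynomial capacities, minimum $(s,t)$-cut requires $\Omega(n^2/p^5)$ space \cite{ACK19}. Trabelsi \cite{Tra26} showed that $\tO(n)$ bits of potentials suffice to \emph{verify} a maximum flow value in one pass.

\paragraph{Convex optimization}
Giving more weight to important constraints goes back to Vaidya \cite{Vai96} and to Lee and Sidford \cite{LS14}. Lemma~\ref{lem:path} follows the usual long-step analysis of barrier methods \cite{dH94}. Our thresholds are a smooth form of the standard convex formula for the sum of the largest entries of a vector \cite{RU00}. Re-solving after fetching violated constraints is in the spirit of Clarkson \cite{Cla95}. Sparsifiers for Huber-like losses are known in greater generality \cite{JLLS24}, and cycle cancelling was used to round flows in streams in \cite{AJJST22}.

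\paragraph{Expanders in simple graphs}
The observation that simplicity forces dense pieces to be large also underlies the edge-connectivity algorithm of Kawarabayashi and Thorup \cite{KT19}. Bounding the number of small eigenvalues by a trace is a standard argument for threshold rank \cite{ABS15}.

\section{Preliminaries}

\subsection{General Notations}
The input is a directed graph $G=(V,E)$ on $n$ nodes with no loops or parallel arcs, where $n$ exceeds a large constant. Arc $e$ has an integer capacity $1\le U_e\le W$ and an integer cost $k_e$ with $|k_e|\le W$, where $W=n^{O(1)}$. Write $s_+=\max(s,0)$. For $\delta\in\mathbb R^V$ and $e=(u,v)$, write $\delta_e=\delta_u-\delta_v$. For $f\in\mathbb R^E$, let $\cost(f)=\sum_e k_ef_e$, and let $\ex(f)\in\mathbb R^V$ be the vector of net outflows.

\subsection{Circulations and Potentials}
Let $\OPT$ be the minimum cost of a circulation $f$ with $0\le f_e\le U_e$. For potentials $x\in\mathbb R^V$ define
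\[
z_e(x)=x_u-x_v-k_e\quad\text{for }e=(u,v),\qquad F(x)=\sum_e U_e\,z_e(x)_+ .
\]

\begin{fact}[Duality, see \cite{AMO93}]\label{fact:dual}
$\min F=-\OPT$, and the minimum is attained at an integral $x^*\in[0,nW]^V$. If $x$ and $f$ are both optimal, then $z_e(x)\le0$ whenever $f_e<U_e$, and $z_e(x)\ge 0$ whenever $f_e>0$.
\end{fact}

We search in the box $\cX=[0,X]^V$, where $X=nW+2$.

\subsection{Spectral Sparsifiers}
A \emph{sparsifier} of an undirected weighted graph with Laplacian $\mathbf L$ is a reweighted subgraph whose Laplacian lies between $\mathbf L/2$ and $2\mathbf L$ in the semidefinite order. In particular it preserves weighted degrees within a factor $2$. When we sparsify a set of arcs we ignore their directions.

\begin{fact}[\cite{BSS12}, see \cite{McG14}]\label{fact:sparse}
For weights in $[1,n^{O(1)}]$, a sparsifier can be computed deterministically in one pass and $\tO(n)$ space.
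\end{fact}

This is the merge-and-reduce method. Its reduction step needs a $(1\pm1/\Theta(\log n))$-approximation with $\tO(n)$ edges. One exists by \cite{BSS12}, and exhaustive search finds it in $\tO(n)$ space.

For $r>0$ let $h_r(s)=s^2-|s|^3/(3r)$ if $|s|\le r$, and $h_r(s)=r|s|-r^2/3$ otherwise. This function is convex, and
\begin{equation}\label{eq:h}
\tfrac23\min(s^2,r^2)\le h_r(s)\le\min(s^2,r|s|).
\end{equation}

\begin{lemma}\label{lem:huber}
A sparsifier preserves the weighted sum of $h_r(\delta_e)$ over the edges within a factor $2$, for all $\delta$ and $r$.
\end{lemma}
\begin{proof}
Let $\delta^\theta$ be $\delta$ with every coordinate clipped to $[\theta,\theta+r]$. Direct integration gives $h_r(\delta_e)=\frac1r\int_{\mathbb R}(\delta^\theta_e)^2\,d\theta$. Apply the sparsifier guarantee to each $\delta^\theta$.
\end{proof}

\subsection{Precision and Internal Computations}
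All functions below have values and Lipschitz constants bounded by $n^{O(1)}$ on the ranges used. We evaluate them with $O(\log n)$ bits, to an additive error $n^{-c}$ for as large a constant $c$ as needed, and we suppress these errors. Rounding is deterministic, so a test applied to an arc gives the same answer in every pass.

Between passes we need two kinds of computation on the stored data. One is minimizing a convex Lipschitz function over a box to accuracy $n^{-c}$, which we do by the subgradient method. The other is solving sparse positive definite systems of condition number $n^{O(1)}$, which we do by Richardson iteration. Both use space near-linear in the size of the data.

\section{Motivating Examples and the Balancing Procedure}\label{sec:smooth}

The first two subsections only motivate the definitions that follow. No proof relies on them.

\subsection{A Hidden Chain}
Consider a path $v_1\to v_2\to\dots\to v_n$ hidden among a dense set of arcs that point backwards. Suppose we repeatedly compute a minimum $(v_1,v_n)$-cut of the stored arcs, and use a pass to fetch the arcs that cross it. Each pass may reveal just one arc of the path, which exposes the next one. So it is not enough that few arcs matter. We must also store arcs that anticipate such chains.

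\subsection{A Layer of Intermediate Density}
Suppose that all weights are $1$, and that the arcs of some scale form a graph of degree $d=n/p$. A budget of $B=n^2/p^2$ lets $B/d=d$ nodes move, which may be an entire neighborhood. No proper subset of a node's arcs is then safe, and we would need $nd=n^2/p$ space. If these arcs have weight $n/d$ instead, only $B/n$ nodes can move, and the total weight is still $O(n^2)$.

\subsection{The Smoothed Objective}
Let $\cD$ be the set of powers of two in $[1,4n]$, called \emph{levels}. Let $q=\lceil3\log_2n\rceil+3$ and $\psi(s)=\frac1q\ln(1+e^{qs})$. Then $0<\psi'<1$, $\psi'(0)=\frac12$ and $0<\psi''\le q\psi'$. Besides $x\in\cX$, our variables are a \emph{scale} $\ell_e>0$ for each arc and a \emph{threshold} $\tau_{u,D}\in\mathbb R$ for each node $u$ and level $D$. For a parameter $\mu>0$ define
\begin{align*}
\Psi_\mu(x,\ell,\tau)&=\frac1\mu\,C(x,\ell)+A(\ell,\tau),\qquad
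C(x,\ell)=\sum_e U_e\frac{(\ell_e+z_e(x))^2}{4\ell_e},\\
A(\ell,\tau)&=\sum_eA_e(\ell_e)+n\sum_{u,D}\bigl(\tau_{u,D}+3Le^{-\tau_{u,D}/L}\bigr),\\
A_e(\ell)&=-\ln\ell+\sum_{D\in\cD}D\bigl(\psi(\tau_{u,D}-\ln\ell)+\psi(\tau_{v,D}-\ln\ell)\bigr)\quad\text{for }e=(u,v).
\end{align*}
The number $L=\Theta(\log n)$ is fixed below. The function $\Psi_\mu$ is jointly convex and attains its minimum $\Psi^*_\mu$. Moreover, $A$ is convex as a function of $(\ln\ell,\tau)$. Put
\[
\Phi^\tau(x)=\min_\ell\Psi_\mu(x,\ell,\tau),\qquad \Phi_\mu(x)=\min_\tau\Phi^\tau(x),\qquad \gap_\mu(x)=\Phi_\mu(x)-\Psi_\mu^* .
\]

The \emph{share} of $(u,D)$ in an incident arc of scale $\ell$ is $D\psi'(\tau_{u,D}-\ln\ell)$. The \emph{weight} of $e$ is $\nu_e(\ell)=-\ell A_e'(\ell)$, which is $1$ plus the sum of all shares in $e$. Hence $1\le\nu_e\le17n$, the function $\nu_e(\ell)$ is nonincreasing, and $\ell^q\nu_e(\ell)$ is nonincreasing in $1/\ell$.

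Let $c_e=U_e/(2\mu)$. Up to a term independent of $x$, we have $\Phi^\tau(x)=\sum_e\varphi_e(z_e(x))$, where $\varphi_e(z)=\min_{\ell}\{c_e(\ell+z)^2/(2\ell)+A_e(\ell)\}$. The minimizing scale is the unique root of
\begin{equation}\label{eq:scale}
c_e\,\frac{\ell^2-z^2}{2\ell}=\nu_e(\ell),
\end{equation}
and $\varphi_e'(z)=c_e(1+z/\ell)$. From now on $\ell_e$ and $\nu_e$ denote the values at this root, unless stated otherwise. They are computed from $x$ and $\tau$ when the arc arrives, and are never stored for all arcs.

By \eqref{eq:scale}, $|z|<\ell$ and $2/c_e\le\ell\le|z|+34n/c_e$. We only use $\mu=n^{\pm O(1)}$, so we can fix $L=\Theta(\log n)$ with $L\ge4\ln n$ such that $|\ln\ell_e|\le L/4$ always holds.

\begin{lemma}\label{lem:arc}
Fix an arc and a value $z$, with scale $\ell$ and weight $\nu$. Omit the subscript $e$, and let $R(s)=\varphi(z+s)-\varphi(z)-\varphi'(z)s$.
\begin{enumerate}
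\item If $|s|\le\ell/(2q)$, then $\nu/(2\ell^2)\le\varphi''(z+s)\le10q\nu/\ell^2$.
\item Suppose $z\ge0$. Then $R'(s)\le2\nu/\ell$ for $s\ge0$, and $|R'(s)|\le2c$ for $s\le0$. Moreover $R(s)\ge c|s|/4$ for $s\le-6\ell$. The mirror statements hold for $z<0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y=z/\ell$, so that \eqref{eq:scale} reads $c(1-y^2)=2\nu/\ell$. Let $b=2|\nu'(\ell)|/c$, which lies in $[0,q(1-y^2)]$. Differentiating \eqref{eq:scale} gives
\[
\frac{d\ell}{dz}=\frac{2y}{1+y^2+b},\qquad \varphi''(z)=\frac c\ell\cdot\frac{1-y^2+b}{1+y^2+b}\in\Bigl[\frac{\nu}{\ell^2},\ \frac{2(1+q)\nu}{\ell^2}\Bigr].
\]
In particular the scale is $1$-Lipschitz in $z$. For $|s|\le\ell/(2q)$ the scale changes by a factor $1\pm1/(2q)$, so the weight stays in $[0.6\nu,2\nu]$. This proves the first item.

For the second, $\varphi'$ takes values in $(0,2c)$, and for $s\ge0$ we have $R'(s)\le c(1-y)\le2\nu/\ell$. At $s=-3\ell$ we have $z+s\le-2\ell$ and the scale is at most $4\ell$, so $R'(-3\ell)\le-c/2$. Convexity gives $R(s)\ge\frac c2(|s|-3\ell)$ for $s\le-3\ell$. The mirror statements follow because $\varphi(z)-cz$ is even.
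\end{proof}

\subsection{The Balancing Procedure}
The \emph{load} $\omega_{u,D}$ is the sum of the shares of $(u,D)$ over the arcs at $u$. Given $x$ and $\tau$, one pass computes all loads. Note that
\[
\partial A/\partial\tau_{u,D}=n+\omega_{u,D}-3ne^{-\tau_{u,D}/L}.
\]
Fix an accuracy $\eps=n^{-\Theta(1)}$. We call $\tau$ \emph{balanced} for $x$ if the absolute values of these derivatives sum to at most $\eps/(3L)$.

\begin{lemma}[The \BAL{} Procedure]\label{lem:bal}
Given $\mu$ and $x$, a balanced $\tau$ can be found in $O(\log^3n)$ passes and $\tO(n)$ space. Every balanced $\tau$ satisfies:
\begin{enumerate}
\item $-L/2\le\tau_{u,D}\le2L$ and $\omega_{u,D}\le4n$. Hence $\sum_e\nu_e=O(n^2\log n)$.
\item If $\tau_{u,D}\le L/2$, then $\omega_{u,D}\ge0.8n$.
\item $\Phi^\tau(x)\le\Phi_\mu(x)+\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Balance means $\omega_{u,D}=n(3e^{-\tau_{u,D}/L}-1)\pm\eps$. Nonnegativity of the load gives $\tau_{u,D}\le2L$. If $\tau_{u,D}<-L/2$, each of the at most $2n$ shares is at most $4ne^{-qL/4}$, so the load is less than $n$, contradicting balance. The bounds on the load follow by substitution. The exact minimizer of $\Phi^\tau(x)$ over $\tau$ is also balanced, so it is within $3L$ of $\tau$ in each coordinate. The third item follows by convexity.

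To find $\tau$, start from $0$ and in each pass apply to all $i=(u,D)$ the update
\[
\tau_i\leftarrow\tau_i+\frac1{2q}\Bigl(\ln(3n)-\frac{\tau_i}L-\ln\bigl(n+\omega_i(\tau)\bigr)\Bigr).
\]
The exact minimizer is a fixed point. We show that the update is a contraction. Take $\tau,\tau'$, and let $d_i=\tau_i-\tau'_i$ and $d=\max_i|d_i|$. The left side of \eqref{eq:scale} increases with $\ell$, and the right side is an increasing function of the differences $\tau_i-\ln\ell$. Hence the two values of each $\ln\ell_e$ differ by at most $d$. The argument of $\psi'$ in a share of $i$ therefore changes by an amount in $[d_i-d,d_i+d]$, an interval that contains $0$. As $0<\psi''\le q\psi'$, the value $\ln(n+\omega_i)$ changes by an amount in $[q(d_i-d),q(d_i+d)]$. After the update, the difference in coordinate $i$ is thus at most
\[
d_i\Bigl(1-\frac1{2qL}\Bigr)+\frac{d-d_i}2\le d\Bigl(1-\frac1{2qL}\Bigr),
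\]
and the lower bound is symmetric. So $O(qL\log n)$ passes reach any inverse-polynomial accuracy.
\end{proof}

The next lemma shows that freezing balanced thresholds loses only a polylogarithmic factor in the available progress.

\begin{lemma}\label{lem:freeze}
Let $\lambda_1=1/(qL)$. If $\tau$ is balanced for $x$, then
\[
\min_{\cX}\Phi^\tau\le(1-\lambda_1)\Phi^\tau(x)+\lambda_1\Psi^*_\mu+\eps .
\]
\end{lemma}
\begin{proof}
Let $\ell,\nu$ be the scales and weights at $(x,\tau)$, and let $(x',\ell',\tau')$ minimize $\Psi_\mu$. Write $\ell'_e=(1+r_e)\ell_e$, so $-1<r_e\le r_{\max}:=e^{L/2}-1$. By convexity of $A$ in $(\ln\ell,\tau)$ and balance,
\begin{equation}\label{eq:low}
A(\ell',\tau')\ge A(\ell,\tau)-\sum_e\nu_e\ln(1+r_e)-\eps .
\end{equation}
Since $\ell^q\nu_e(\ell)$ is nondecreasing in $\ell$, for every $s>-1$,
\[
A_e((1+s)\ell_e)-A_e(\ell_e)\le-\nu_e\int_0^s(1+w)^{-q-1}dw=-\frac{\nu_e}q\bigl(1-(1+s)^{-q}\bigr).
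\]
We claim that $\chi(r):=\frac1q(1-(1+\lambda_1r)^{-q})-\lambda_1\ln(1+r)$ is nonnegative on $(-1,r_{\max}]$. We have $\chi(0)=0$, and $\chi'(r)$ has the sign of $1+r-(1+\lambda_1r)^{q+1}$. This last function is concave, vanishes at $0$, and has positive slope there. So $\chi$ decreases on $(-1,0]$, and on $[0,\infty)$ it first increases and then decreases. Finally, $\lambda_1r_{\max}\ge1$ gives $\chi(r_{\max})\ge\frac1{2q}-\frac{\lambda_1L}2=0$.

Now move $(x,\ell)$ a fraction $\lambda_1$ of the way to $(x',\ell')$, keeping $\tau$. By the claim and \eqref{eq:low}, the new value of $A$ is at most
\[
A(\ell,\tau)-\lambda_1\sum_e\nu_e\ln(1+r_e)\le(1-\lambda_1)A(\ell,\tau)+\lambda_1A(\ell',\tau')+\eps .
\]
Adding the convex function $C/\mu$ proves the lemma.
\end{proof}

\section{The Main Algorithm}\label{sec:main}

This section proves Theorem~\ref{thm:main} and its consequences, assuming the following lemma, which is proved in Section~\ref{sec:egs}. Throughout, $B=n^2/p^2\ge n$.

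\begin{lemma}[The \EGS{} Procedure]\label{lem:step}
There is $\alpha=1/\log^{O(1)}n$ and a deterministic procedure that, given $\mu$ and $x\in\cX$ with $\gap_\mu(x)\le3B$, uses $\tO(1)$ passes and $\tO(B)$ space and returns $x^+\in\cX$ with
\[
\gap_\mu(x^+)\le(1-\alpha)\gap_\mu(x)+3\eps .
\]
\end{lemma}

\paragraph{Parameter Selection.}
Let $\eta=1/(p\ln n)$, $\mu_{\max}=2n^2WX$ and $\mu_{\min}=1/(n^4W)$. The accuracy $\eps$ is a sufficiently small inverse polynomial, as required in Claim~\ref{cl:frac}.

\paragraph{The Algorithm}
\begin{enumerate}
\item Set $\mu=\mu_{\max}$ and $x=0$.
\item\label{st:loop} While $\mu>\mu_{\min}$: divide $\mu$ by $1+\eta$, and then update $x$ by $\lceil2/\alpha\rceil$ calls to \EGS.
\item\label{st:polish} Make $O(\alpha^{-1}\log n)$ more calls, so that $\gap_\mu(x)\le4\eps/\alpha$. Compute a balanced $\tau$ for $x$.
\item\label{st:pot} Among the at most $n+1$ intervals of $\theta\in[0,1)$ on which the vector $\lfloor x+\theta\mathbf 1\rfloor$ is constant, take a longest one. Output that vector as the potentials.
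\item\label{st:flow} In a last pass, give each arriving arc the flow $f_e=\frac{U_e}2(1+z_e/\ell_e)\in[0,U_e]$. Keep the arcs with non-integral flow as an undirected forest. When an arc closes a cycle, push flow around the cycle, in a direction that does not increase the cost, until some arc becomes integral. Output and forget every arc whose flow is integral. At the end, round the flow on each forest arc to the nearest integer and output it.
\end{enumerate}

\subsection{Pass and Space Analysis}
Step~\ref{st:loop} has $O(\eta^{-1}\log n)=\tO(p)$ iterations. Each of them makes $\tO(1)$ passes, and so do the remaining steps. Between calls we keep only $\mu$ and $x$, and the forest has fewer than $n$ arcs. The space is therefore $\tO(B)$.

\subsection{Correctness Analysis}

We first show that every call meets the hypothesis of Lemma~\ref{lem:step}.

\begin{lemma}\label{lem:path}
If $\gap_\mu(x)\le B$ and $\mu'=\mu/(1+\eta)$, then $\gap_{\mu'}(x)\le3B$.
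\end{lemma}
\begin{proof}
Let $y$ be a triple minimizing $\Psi_\mu$, with scales $\ell_e$ and weights $\nu_e$. Its thresholds are balanced, so $S:=\sum_e\nu_e=O(n^2\log n)$. Let $y'$ be any triple, with arbitrary scales $\ell'_e=e^{s_e}\ell_e$, and let $\Delta=\Psi_\mu(y')-\Psi_\mu(y)$. Convexity and the optimality conditions at $y$ give
\[
\frac{C(y')-C(y)}\mu\ge\sum_e\nu_e(e^{s_e}-1),\qquad
\Delta_0:=A(y')-A(y)+\sum_e\nu_es_e\ge0 .
\]
Hence $\Delta\ge\Delta_0+\sum_e\nu_e(e^{s_e}-1-s_e)$. Since $e^s-1-s\ge\frac13\min(s^2,|s|)$, we have $|s|\le\xi+3(e^s-1-s)/\xi$ for all $\xi\in(0,1]$. Taking $\xi=12\eta$,
\[
\eta\,|A(y')-A(y)|\le\eta\Delta_0+\eta\sum_e\nu_e|s_e|\le12\eta^2S+\Delta/4 .
\]
Now $\Psi_{\mu'}=(1+\eta)\Psi_\mu-\eta A$, so
\[
-12\eta^2S\le\Psi_{\mu'}(y')-\Psi_{\mu'}(y)\le\tfrac43\Delta+12\eta^2S .
\]
Apply the lower bound to the minimizer of $\Psi_{\mu'}$, and the upper bound to the triple attaining $\Phi_\mu(x)$. This gives $\gap_{\mu'}(x)\le\frac43B+24\eta^2S\le3B$.
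\end{proof}

Since $0<\varphi_e'<U_e/\mu$, the initial gap is at most $2n^2WX/\mu_{\max}=1\le B$. In each iteration of Step~\ref{st:loop} the gap grows to at most $3B$. It stays at most $3B$ during the calls, and ends at most $3Be^{-2}+3\eps/\alpha\le B$. Step~\ref{st:polish} is therefore valid as well.

\begin{claim}\label{cl:frac}
Let $\eps_1=1/(4nW)$, and let $f$ be the flow of Step~\ref{st:flow} before any pushing. Then
\[
F(x)\le\min F+\eps_1,\qquad \cost(f)\le\OPT+\eps_1,\qquad \|\ex(f)\|_1\le\eps_1 .
\]
\end{claim}
\begin{proof}
We have $\nabla\Phi^\tau(x)=\ex(f)/\mu$. Also, $\Phi^\tau(x)$ is within $5\eps/\alpha$ of its minimum over $\cX$, and its Hessian has norm $n^{O(1)}$. For small enough $\eps$ it follows that
\[
\langle\ex(f),x-x'\rangle\le\mu\qquad\text{for all }x'\in\cX,
\]
since otherwise a short step towards $x'$ would gain more than $5\eps/\alpha$.

By \eqref{eq:scale}, $U_e(z_e)_+-f_ez_e=\frac12U_e|z_e|(1-|z_e|/\ell_e)\le2\mu\nu_e$. Summing, and using $\mu(1+2\sum_e\nu_e)\le\eps_1$, we get for all $x'\in\cX$
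\[
F(x)\le\langle\ex(f),x'\rangle-\cost(f)+\eps_1=\sum_ef_ez_e(x')+\eps_1 .
\]
Taking $x'=x^*$ gives the first inequality. Taking $x'_v=X$ where the net outflow is negative, and $x'_v=0$ elsewhere, gives $\cost(f)\le\OPT-\frac X2\|\ex(f)\|_1+\eps_1$. On the other hand,
\[
\cost(f)\ge\langle\ex(f),x^*\rangle-F(x^*)\ge\OPT-\tfrac{nW}2\|\ex(f)\|_1 .
\]
Since $X=nW+2$, the other two inequalities follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For uniform $\theta\in[0,1)$, the number $z_e(\lfloor x+\theta\mathbf 1\rfloor)$ has mean $z_e(x)$ and is supported on two consecutive integers. So the mean of $F(\lfloor x+\theta\mathbf 1\rfloor)$ is $F(x)\le\min F+\eps_1$. All these values are integers, so a non-optimal vector occupies an interval of length at most $\eps_1<1/(n+1)$. Hence Step~\ref{st:pot} outputs optimal potentials.

Pushing in Step~\ref{st:flow} preserves the net outflows and the capacity constraints, and does not increase the cost. At the end of the pass, each forest arc is the only non-integral arc across some cut. Its flow is thus within $\|\ex(f)\|_1\le\eps_1$ of an integer. After rounding, every net outflow is an integer of absolute value at most $(n+1)\eps_1<1$, so it is zero. The cost is an integer that is at most $\OPT+(1+nW)\eps_1<\OPT+1$, so it is optimal.
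\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow} and Corollary~\ref{cor:match}]
Each problem becomes a circulation problem after adding $O(n)$ arcs, which we append to the stream.

For \MF{}, give the input arcs cost $0$. Add a node $r$, an arc $(t,r)$ of cost $-1$ and an arc $(r,s)$ of cost $0$, both of capacity $nW$. An optimal circulation gives a maximum flow and leaves the new arcs unsaturated. So optimal integral potentials satisfy $x_s\ge x_t+1$. The cut $\{v:x_v\ge x_s\}$ has capacity at most $F(x)$, which is the flow value.

For matching, use the standard unit-capacity network with negated weights as costs and a return arc of cost $0$. Keep the at most $n$ input arcs that carry flow.

For distances from $s$, give the input arcs capacity $n$ and use their lengths as costs. Add a node $r$, an arc $(r,s)$ of cost $0$ and capacity $n$, and for each $v\ne s$ an arc $(v,r)$ of cost $-nW$ and capacity $1$. In every optimal circulation, $(v,r)$ carries flow exactly when $v$ is reachable. One optimal circulation routes along a shortest-path tree and saturates no input arc. By Fact~\ref{fact:dual}, the distance to a reachable $v$ is $x_s-x_v$.
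\end{proof}

\section{The Expanders-Guided Storing Procedure}\label{sec:egs}

This section proves Lemma~\ref{lem:step}. Fix $\mu$ and $x$ with $\gap_\mu(x)\le3B$, and compute a balanced $\tau$. All scales and weights below are those at $(x,\tau)$. A \emph{step} is a vector $\delta$ with $x+\delta\in\cX$. With $g=\nabla\Phi^\tau(x)$, and $R_e$ as in Lemma~\ref{lem:arc}, the change in the objective is
\[
\Gamma(\delta):=\Phi^\tau(x+\delta)-\Phi^\tau(x)=\langle g,\delta\rangle+\sum_eR_e(\delta_e).
\]
By Lemma~\ref{lem:bal}, $\Gamma(\delta)\ge-4B$ for every step.

Let $\Lambda=\lceil C_0\log n\rceil$ for a sufficiently large constant $C_0$, and set
\[
\lambda=\Lambda^{-5},\qquad \mathcal E=\Lambda^{13}B,\qquad \kappa=\lceil\Lambda^{15}B/n\rceil,\qquad \kappa^+=\Lambda^4\kappa .
\]

\paragraph{Classes.}
Round $\ell_e,\nu_e,c_e$ down to powers of two $\rho,\bar\nu,\bar c$. The \emph{class} of $e$ consists of these three numbers and of whether $z_e\ge0$. There are $O(\log^3n)$ classes. A class is \emph{heavy} if $\bar\nu>n$, and \emph{light} otherwise.

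We view each class as a simple bipartite graph. Every node has a tail \emph{port} and a head port, and the arc $(u,v)$ joins the tail port of $u$ to the head port of $v$. A port inherits the value of $\delta$ from its node.

For a class, let $a=\rho/\Lambda^4$. Let $(\gamma^+,\gamma^-)=(\bar\nu/\rho,\bar c)$ if $z_e\ge0$, and swap the two otherwise. Define
\[
T_r(s)=\gamma^+(s-r)_++\gamma^-(-s-r)_+ .
\]
By Lemma~\ref{lem:arc}, $\varphi_e''(z_e+s)$ is within a factor $\Lambda$ of $\bar\nu/\rho^2$ when $|s|\le\rho/\Lambda$. Together with convexity and the second item of that lemma, this gives
\begin{align}
R_e(s)&\le\frac{\Lambda\bar\nu}{2\rho^2}\min(s^2,r^2)+4T_r(s)&&\text{for all $s$ and }0<r\le\rho/\Lambda,\label{eq:P1}\\
R_e(s)&\ge\frac{\bar\nu}{2\Lambda\rho^2}\min\bigl(s^2,\rho|s|/\Lambda\bigr)&&\text{for all }s,\label{eq:P2}\\
R_e(s)&\ge T_0(s)/(2\Lambda^2)&&\text{for }|s|\ge12\rho.\label{eq:P3}
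\end{align}

\paragraph{Scores.}
Fix a light class, and let $D=4\bar\nu\in\cD$. Let $P$ be the set of nodes $u$ with $\tau_{u,D}<\ln(2\rho)$. Both ends of an arc $e$ of the class lie in $P$, because their level-$D$ shares are less than $\nu_e<D/2$, which forces their thresholds below $\ln\ell_e$.

Let $G_\rho$ consist of \emph{all} arcs with $\ell_e\le4\rho$, weighted by $\nu_e$. Let $\mathbf L$ be its Laplacian and $\tilde{\mathbf L}$ that of a sparsifier. With $J=\lceil\log_2n\rceil$ define
\[
Q=\tilde{\mathbf L}+I,\qquad N=\tfrac n{16}\operatorname{diag}(\mathbf 1_P),\qquad \Pi=\bigl((Q+N)^{-1}N\bigr)^J,
\]
\[
\score(u,v)=(\mathbf 1_u-\mathbf 1_v)^\top\Pi Q^{-1}\Pi^\top(\mathbf 1_u-\mathbf 1_v).
\]
An arc of the class is \emph{inner} if its score is at most $1/(100\mathcal E)$, and \emph{outer} otherwise. One may think of $\Pi$ as averaging over expanders, and of inner arcs as lying inside them. A score is computed from the sparsifier by $O(J)$ linear solves. Let $d_u$ be the number of inner arcs of the class at port $u$, and call $u$ \emph{busy} if $d_u>\kappa^+$.

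\paragraph{The \EGS{} Procedure}
\begin{enumerate}
\item In one pass, compute $g$, store the arcs of all heavy classes, and sparsify every $G_\rho$.
\item In one pass, store the outer arcs of all light classes and compute the degrees $d_u$.
\item\label{st:H} In one pass, compute \emph{representative weights} $w_e\ge0$ on the inner arcs of each light class, storing only the arcs with $w_e>0$.
\begin{enumerate}
\item An arc with a non-busy port gets weight $1$.
\item An arc with two busy ports gets one of $\kappa^+$ colors. We choose a color that, at each of its two ports $u$, has so far been used fewer than $3d_u/\kappa^+$ times. Fewer than $\kappa^+/3$ colors are excluded at each port, so one is available. Each color is sparsified separately, as a unit-weight graph on the ports, and this defines $w_e$.
\end{enumerate}
\item Give each light class a set of ports $Z=\emptyset$. For $j=0,1,\dots,\Lambda^3-1$, do the following round.
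\begin{enumerate}
\item Call an inner arc \emph{implicit} if neither of its ports is in $Z$. Call all other arcs of $G$ \emph{explicit}. In one pass, store the explicit inner arcs. Also sparsify the implicit arcs of each class, as a unit-weight graph on $V$, obtaining weights $w'_e$.
\item Define the following convex functions, where $\rho,\bar\nu,a,T$ refer to the class of $e$:
\begin{align*}
\cT_j(\delta)&=\sum_{e\text{ implicit}}w_eT_{3a}(\delta_e),\qquad
\mathcal K_j(\delta)=\sum_{e\text{ implicit}}\frac{2\Lambda\bar\nu}{\rho^2}\,w'_e\,h_{9a}(\delta_e),\\
M_j(\delta)&=\langle g,\delta\rangle+\sum_{e\text{ explicit}}R_e(\delta_e)+\mathcal K_j(\delta)+68\,\cT_j(\delta).
\end{align*}
Let $\beta=a_{\min}/(2X)$, where $a_{\min}\le1$ is an inverse-polynomial lower bound on all values of $a$. Find a step $\delta^j$ that minimizes $M_j$ up to an additive $\beta\eps/2$ and has $M_j(\delta^j)\le M_j(0)=0$.
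\item\label{st:match} In each light class, take a maximal matching among the implicit arcs with $w_e>0$ and $|\delta^j_e|>2a$. Add all matched ports to $Z$.
\end{enumerate}
\item Return $x^+=x+\delta^j$, for the round $j$ with the smallest $M_j(\delta^j)$.
\end{enumerate}

\paragraph{Pass and Space Analysis}
The procedure makes $\Lambda^3+3$ passes after \BAL. For the space, the main point is that there are few outer arcs. This is the spectral form of the statement that a simple graph has few large expanders.

Choose a basis $\phi_1,\dots,\phi_n$ that is orthonormal with respect to $Q$ and satisfies $N\phi_k=\xi_kQ\phi_k$, where $\xi_k\ge0$. Then $\Pi\phi_k=\sigma_k\phi_k$ with $\sigma_k=(\xi_k/(1+\xi_k))^J$, and $Q^{-1}=\sum_k\phi_k\phi_k^\top$. Hence
\begin{equation}\label{eq:score}
\score(u,v)=\sum_k\sigma_k^2\bigl(\phi_k(u)-\phi_k(v)\bigr)^2 .
\end{equation}

\begin{claim}\label{cl:few}
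At most $36D$ of the $\xi_k$ exceed $1$. Consequently, each light class has $O(\mathcal E)$ outer arcs.
\end{claim}
\begin{proof}
Let $u\in P$. Since $\tau_{u,D}<\ln(2\rho)\le L/2$, Lemma~\ref{lem:bal} gives $\omega_{u,D}\ge0.8n$. An arc of scale above $4\rho$ has share at most $D2^{-q}$, and all such arcs together contribute at most $1$. So the shares of $(u,D)$ in $G_\rho$ sum to at least $n/2$. Normalize them to a probability distribution $(\pi_{uv})_v$ on the neighbors of $u$. At most two arcs join $u$ and $v$, so $\pi_{uv}\le4D/n$. The weight of an arc is at least the sum of the shares of its two ends, so for all $y\in\mathbb R^V$,
\[
\frac n2\sum_{u\in P}\sum_v\pi_{uv}(y_u-y_v)^2\le y^\top\mathbf Ly\le2y^\top Qy .
\]

Let $Y$ be the span of the $\phi_k$ with $\xi_k>1$, and write $\|y\|_P^2=\sum_{u\in P}y_u^2$. A nonzero $y\in Y$ has $y^\top Qy<\frac n{16}\|y\|_P^2$, and therefore
\[
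\sum_{u\in P}\sum_v\pi_{uv}(y_u-y_v)^2<\tfrac14\|y\|_P^2 .
\]
Let $\mathbf C$ be the diagonal matrix of the column sums of $\pi$, omitting zero columns. Jensen's inequality and the triangle inequality give
\[
\|\pi y\|>\tfrac12\|y\|_P,\qquad \|\mathbf C^{1/2}y\|=\Bigl(\sum_{u\in P,\,v}\pi_{uv}y_v^2\Bigr)^{1/2}\le\tfrac32\|y\|_P .
\]
Thus $\mathbf C^{1/2}$ is injective on $Y$, and $\pi\mathbf C^{-1/2}$ has at least $\dim Y$ singular values that are at least $1/3$. Its squared Frobenius norm is $\sum_v\sum_u\pi_{uv}^2/\mathbf C_{vv}\le n\cdot4D/n$. Hence $\dim Y\le36D$.

If $\xi_k\le1$, then $\sigma_k\le2^{-J}\le1/n$. So $\sum_k\sigma_k^2\le37D$. The arcs of the class lie in $G_\rho$ and have weight at least $\bar\nu=D/4$. By \eqref{eq:score}, their scores sum to at most
\[
\frac4D\sum_k\sigma_k^2\,\phi_k^\top\mathbf L\phi_k\le\frac4D\cdot37D\cdot2=O(1).
\]
The bound on the number of outer arcs follows.
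\end{proof}

The heavy classes have $O(n\log n)$ arcs in total, by Lemma~\ref{lem:bal}. Step~\ref{st:H} uses $\tO(n\kappa^+)$ space per class for its arcs, counters and sparsifiers. Claim~\ref{cl:upper} below shows that $|Z|\le2\kappa\Lambda^3$, so each class has $\tO(n\kappa)$ explicit inner arcs. Since $n\kappa=\tO(B)$, the total space is $\tO(B)$.

\paragraph{Correctness Analysis}
We measure a step by the weight of the arcs it moves,
\[
\mov(\delta)=\sum_e\nu_e\min\bigl(\delta_e^2/\ell_e^2,\,1\bigr),
\]
and call it \emph{tame} if $\mov(\delta)\le\Lambda^4B$.

\begin{claim}\label{cl:tame}
If $\Gamma(\delta)\le1$, then $\mov(\delta)<\Lambda^4B$.
\end{claim}
\begin{proof}
For an arc $e$ and $s=\delta_e$, the lower bound on $\varphi_e''$ gives
\[
\tfrac12R_e(s)-R_e(s/2)=\frac12\int_0^{|s|}\min(w,|s|-w)\,\varphi_e''(z_e\pm w)\,dw\ge\frac{\bar\nu}{4\Lambda\rho^2}\min\Bigl(\frac{|s|}2,\frac\rho\Lambda\Bigr)^2,
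\]
where the sign is that of $s$. The right side is at least $\nu_e\min(s^2/\ell_e^2,1)/(8\Lambda^3)$. Summing over the arcs, $\mov(\delta)/(8\Lambda^3)\le\frac12\Gamma(\delta)-\Gamma(\delta/2)\le1+4B$.
\end{proof}

The next claim is the counterpart of the fact that a small cut splits off only a few nodes of an expander.

\begin{claim}\label{cl:rigid}
For every tame step $\delta$ and every light class, there is a set $S$ of at most $\kappa$ ports with the following property. If two ports $u,v\notin S$ are joined by a path of at most three inner arcs, then $|\delta_u-\delta_v|\le a/10$.
\end{claim}
\begin{proof}
The Gaussian kernel is positive semidefinite, so there are unit vectors $y_u$, for $u\in V$, with
\[
\|y_u-y_v\|^2=2\bigl(1-e^{-100(\delta_u-\delta_v)^2/a^2}\bigr).
\]
We apply matrices to $y$ one coordinate at a time, and sum quadratic forms over the coordinates. For an arc $e=(u,v)$ of $G_\rho$ we have $\ell_e\le4\Lambda^4a$, and so $\|y_u-y_v\|^2\le3200\Lambda^8\min(\delta_e^2/\ell_e^2,1)$. Therefore
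\[
y^\top Qy\le6400\Lambda^8\mov(\delta)+n\le\mathcal E .
\]

Expand $y$ in the basis $(\phi_k)$. Since $1-\sigma_k\le\min(1,J/(1+\xi_k))$, we have $\xi_k(1-\sigma_k)^2\le J$. Hence
\[
\frac n{16}\sum_{u\in P}\|y_u-(\Pi y)_u\|^2\le J\cdot y^\top Qy\le J\mathcal E .
\]
Let $S$ consist of both ports of every $u\in P$ with $\|y_u-(\Pi y)_u\|>1/10$. Then $|S|\le3200J\mathcal E/n\le\kappa$.

For an inner arc $(u,v)$, Cauchy--Schwarz and \eqref{eq:score} give
\[
\|(\Pi y)_u-(\Pi y)_v\|^2\le\score(u,v)\cdot y^\top Qy\le1/100 .
\]
So the two ports in the claim satisfy $\|y_u-y_v\|\le5/10$, which implies $|\delta_u-\delta_v|\le a/10$.
\end{proof}

We can now show that the representatives stand in for all implicit arcs. Call nonnegative weights on the inner arcs of a class \emph{regular} if:
\begin{itemize}
\item every arc with a non-busy port has weight $1$; and
\item at every busy port $u$, the total weight is in $[d_u/2,2d_u]$ and each arc has weight at most $8d_u/\kappa^+$.
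\end{itemize}
The all-ones weights are regular. So are the representative weights, because each color has at most $4d_u/\kappa^+$ arcs at $u$ and sparsifiers preserve degrees within a factor $2$.

\begin{claim}\label{cl:sandwich}
Fix a light class with $|Z|\le2\kappa\Lambda^3$. Let $w^1,w^2$ be regular, let $\delta$ be tame, and let $r\ge a$. Then, summing over the implicit arcs of the class,
\[
\sum_ew^1_e\,T_{3r}(\delta_e)\le17\sum_ew^2_e\,T_r(\delta_e).
\]
\end{claim}
\begin{proof}
Let $S$ be as in Claim~\ref{cl:rigid}. Every busy port $u$ has an inner neighbor $u'\notin S$. Define $\dev(u)=\delta_u-\delta_{u'}$ for a tail port, and $\dev(u)=\delta_{u'}-\delta_u$ for a head port. For an inner arc $e$ with ports $u,v$, Claim~\ref{cl:rigid} gives:
\begin{enumerate}
\item[(i)] if $u$ and $v$ are busy, then $|\delta_e-\dev(u)-\dev(v)|\le a/10$, by the path $u',u,v,v'$;
\item[(ii)] if $u$ is busy and $v\notin S$, then $|\delta_e-\dev(u)|\le a/10$, by the path $u',u,v$.
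\end{enumerate}
Let $\Sigma$ be the sum of $d_uT_{1.4r}(\dev(u))$ over the busy ports $u\notin Z$.

By (i), an arc with two busy ports has $T_{3r}(\delta_e)\le T_{1.4r}(\dev(u))+T_{1.4r}(\dev(v))$. Such arcs thus contribute at most $2\Sigma$ to the left side.

Next, $|S\cup Z|\le\kappa^+/32$ and the class is a simple graph. So at a busy port $u$, the arcs leading to $S\cup Z$ have $w^2$-weight at most $d_u/4$, and the other arcs have weight at least $d_u/4$. If $u\notin Z$, these other arcs are implicit, and by (ii) they satisfy $T_r(\delta_e)\ge T_{1.4r}(\dev(u))$. Each arc is counted at most twice, so $\sum_ew^2_eT_r(\delta_e)\ge\Sigma/8$.

The arcs with two busy ports therefore contribute at most $16\sum_ew_e^2T_r(\delta_e)$ to the left side. Every other arc has weight $1$ on both sides, and $T_{3r}\le T_r$.
\end{proof}

\begin{claim}\label{cl:upper}
In every round $j$, we have $\Gamma(\delta)\le M_j(\delta)$ for all tame $\delta$, and the step $\delta^j$ is tame. Moreover, Step~\ref{st:match} adds at most $2\kappa$ ports to each $Z$.
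\end{claim}
\begin{proof}
We use induction on $j$, so that $|Z|\le2\kappa j$. Sum \eqref{eq:P1} with $r=9a$ over the implicit arcs. By \eqref{eq:h} and Lemma~\ref{lem:huber}, the first terms sum to at most $\mathcal K_j(\delta)$. By Claim~\ref{cl:sandwich} with $r=3a$, the second terms sum to at most $68\,\cT_j(\delta)$. So $\Gamma(\delta)\le M_j(\delta)$.

Suppose $\delta^j$ is not tame. By continuity, some $\delta$ on the segment from $0$ to $\delta^j$ has $\mov(\delta)=\Lambda^4B$. This $\delta$ is tame, and convexity gives $\Gamma(\delta)\le M_j(\delta)\le0$. That contradicts Claim~\ref{cl:tame}.

Finally, apply Claim~\ref{cl:rigid} to $\delta^j$. Every inner arc with $|\delta^j_e|>2a$ has a port in $S$, so the matching has at most $\kappa$ arcs.
\end{proof}

Let $\hat\delta$ be a step minimizing $\Gamma$, and let $\delta^\circ=\lambda\hat\delta$. Since $\Gamma(\delta^\circ)\le0$, this step is tame.

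\begin{claim}\label{cl:rounds}
Some round $j$ has $M_j(\delta^j)\le\lambda\Gamma(\hat\delta)+\eps$.
\end{claim}
\begin{proof}
We first bound $M_j(\delta^\circ)$. Let $I_j$ be the sum of $R_e(\hat\delta_e)$ over the implicit arcs of round $j$. By convexity, the linear term and the explicit arcs contribute at most $\lambda(\Gamma(\hat\delta)-I_j)$. By Lemma~\ref{lem:huber}, \eqref{eq:h} and \eqref{eq:P2},
\[
\mathcal K_j(\delta^\circ)\le\sum_{e\text{ implicit}}\frac{4\Lambda\bar\nu}{\rho^2}\min\bigl(\lambda^2\hat\delta_e^2,\ 9a\lambda|\hat\delta_e|\bigr)\le\frac\lambda2I_j .
\]
If $T_a(\delta^\circ_e)\ne0$, then $|\hat\delta_e|>a/\lambda=\Lambda\rho$, and \eqref{eq:P3} gives $T_a(\delta_e^\circ)\le2\Lambda^2\lambda R_e(\hat\delta_e)$. So Claim~\ref{cl:sandwich} with $r=a$ gives $\cT_j(\delta^\circ)\le34\Lambda^2\lambda I_j$. Altogether,
\begin{equation}\label{eq:comp}
M_j(\delta^\circ)\le\lambda\Gamma(\hat\delta)-\frac\lambda2I_j+68\,\cT_j(\delta^\circ)\le\lambda\Gamma(\hat\delta)+\Bigl(68-\frac1{68\Lambda^2}\Bigr)\cT_j(\delta^\circ).
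\end{equation}

Next we bound $M_j(\delta^\circ)$ from below. Let $\cT_{j+1}$ be defined by the sets $Z$ at the end of round $j$. Its terms are a subset of the terms of $\cT_j$, so $M'=M_j-68\,\cT_{j+1}$ is convex. The matching was maximal, so every arc in $\cT_{j+1}$ with $w_e>0$ has $|\delta^j_e|\le2a$. The step $\delta'=\delta^j+\beta(\delta^\circ-\delta^j)$ differs from $\delta^j$ by at most $2X\beta\le a$ across every arc. Hence $\cT_{j+1}$ vanishes at both $\delta^j$ and $\delta'$, and
\[
M_j(\delta^j)-\beta\eps/2\le M_j(\delta')=M'(\delta')\le(1-\beta)M_j(\delta^j)+\beta M'(\delta^\circ).
\]
It follows that $M'(\delta^\circ)\ge M_j(\delta^j)-\eps/2$.

Suppose the claim fails. Then in every round $M_j(\delta^\circ)\ge\lambda\Gamma(\hat\delta)+\eps/2+68\,\cT_{j+1}(\delta^\circ)$. Combining this with \eqref{eq:comp},
\[
\cT_{j+1}(\delta^\circ)\le\Bigl(1-\frac1{68^2\Lambda^2}\Bigr)\cT_j(\delta^\circ)-\frac\eps{136}.
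\]
Since $\cT_0(\delta^\circ)\le n^{O(1)}$, the left side becomes negative within $O(\Lambda^2\log n)$ rounds. This is fewer than $\Lambda^3$ when $C_0$ is large, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
The passes and space were bounded above. By Claims~\ref{cl:upper} and~\ref{cl:rounds},
\[
\Phi^\tau(x^+)\le(1-\lambda)\Phi^\tau(x)+\lambda\min_\cX\Phi^\tau+\eps .
\]
Lemma~\ref{lem:freeze} then gives $\Phi^\tau(x^+)-\Psi^*_\mu\le(1-\lambda\lambda_1)(\Phi^\tau(x)-\Psi_\mu^*)+2\eps$. Finally, $\Phi_\mu(x^+)\le\Phi^\tau(x^+)$ and $\Phi^\tau(x)\le\Phi_\mu(x)+\eps$. The lemma follows with $\alpha=\lambda\lambda_1$.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that exact \MF{}, minimum-cost flow and bipartite matching need no more semi-streaming passes than are currently known for reachability. The algorithm combines threshold weights with the expander-guided approach of \cite{AKT21}. Several questions remain.

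\begin{itemize}
\item The absence of parallel arcs is essential to Claims~\ref{cl:few} and~\ref{cl:sandwich}, much as simplicity is essential in \cite{AKT21}. Parallel arcs arise under contraction, so handling them is the natural next step towards streaming Gomory--Hu trees of weighted graphs.

\item The only internal computation that is not polynomial-time, as described here, is the search in Fact~\ref{fact:sparse}. Replacing it by the streaming sparsifier of Kelner and Levin \cite{KL13} gives a randomized polynomial-time algorithm with the same bounds. We did not try to optimize the running time or the polylogarithmic factors, which are large.

\item The main open question is whether $O(n^{1/2-\eps})$ passes are possible in $\tO(n)$ space. Any such algorithm for \MF{} or bipartite matching would also be a new algorithm for directed reachability.
\end{itemize}

\end{document}
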